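\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}

\begin{document}

\title{The entangling phase of monitored quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When does a monitored random circuit sustain a volume law of entanglement?
We show that under an observability condition this happens exactly when the
circuit fails to purify a mixed state: in every dimension, the entanglement
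per site at long times equals the residual entropy per site of the maximally
mixed state. For the one dimensional brickwork circuit with Haar or Clifford
gates, qubits included, we prove that this common value is positive at small
measurement rates. In particular, the measurement-induced phase transition
exists.
\end{abstract}

\maketitle

\section{Introduction}

A quantum system that is watched while it evolves is subject to two opposing
effects: local interactions create entanglement, and local measurements
destroy it. The standard model of this competition is a brickwork circuit of
random nearest neighbor gates, in which every site is measured with
probability $p$ after every layer. Simulations \cite{LCF18,SRN19} (see also
Ref.\ \cite{CNPS19}) show a phase transition. For small $p$ the entanglement
of a region, in the state conditioned on the outcomes, is proportional to its
volume, while for large $p$ it is not. A large literature has grown from this
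discovery; Ref.\ \cite{FKNV23} is a review.

A second transition was found by Gullans and Huse \cite{GH20}. They start the
circuit in the maximally mixed state, and ask whether the conditional state
retains an extensive entropy. In their one dimensional simulations this
\textit{purification} transition occurs at the same point as the entanglement
transition. The two are now routinely identified, with support from replica
calculations and from arguments based on error correction
\cite{BCA20,JYVL20,CBQA20}. Nothing in the definitions, however, excludes a
phase in which the observer remains ignorant of the initial state while every
pure trajectory is weakly entangled.

Even the existence of the entangling phase has lacked a proof. Percolation
excludes it for $p\ge 1/2$ in one dimension, but yields lower bounds only for
the Schmidt rank or in the limit of infinite local dimension
\cite{SRN19,BCA20,JYVL20}. There are results for fault tolerant circuits
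\cite{Aha00}, for trees \cite{FNS23}, for global random unitaries
\cite{FHH21}, and for the entanglement left by measuring certain shallow
circuits and random tensor networks \cite{BGLS25,MHM25}. Theorems on the
purification of quantum trajectories \cite{MK06,BAGG26} concern a system of
fixed size, where there is no transition. To our knowledge, neither the
coincidence of the two transitions nor the existence of either has been
proved for the standard qubit circuit.

In this paper we prove both statements. The coincidence takes the form of an
identity, valid in every dimension and for every $p>0$: the coefficient of
the volume law is the residual entropy density. We then show that in one
dimension this number is positive for small $p$, whatever the local
dimension.

The identity comes from the method by which van Handel \cite{vH09} proved the
stability of quantum filters. Two observers with different initial states
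eventually make the same predictions of future observations; if the model is
\textit{observable}, their estimates of the system must then agree as well.
That theorem gives no control as the volume grows, so we replace its
martingale argument by a bound on the information gained per site, a device
used for classical filters in Ref.\ \cite{RvH15}. It follows that a pure
trajectory is locally at least as entropic as the mixed one, and in a pure
state local entropy is entanglement. The model and the results are stated in
section \ref{sec:model}, and the identity is proved in section \ref{sec:obs}.
Positivity requires a separate argument. In section \ref{sec:block} we
estimate a large piece of circuit that contains no measurements, and in
section \ref{sec:one} we assemble these pieces by a Peierls expansion. The
idea of summing over domain walls in $L^1$, and taking second moments only
along the wall, is due to McGinley, Ho and Malz \cite{MHM25}. Their criterion
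asks for a large entanglement per bond, and section \ref{sec:block} is what
allows us to treat qubits.

Several questions remain open. We do not show that the residual entropy is
monotone in $p$, so the entangling phase is not proved to be an interval. The
measurement rates for which we prove positivity are far below the numerical
threshold. At general rates the identity concerns regions that are large but
much smaller than the system; we obtain a volume law for half of the system
only when $p$ is small.

\section{The monitored circuit model}
\label{sec:model}

Fix integers $q\ge 2$ and $\nu\ge 1$. A \textit{Weyl operator} on a set of
sites is a tensor product of operators $X^aZ^b$, $0\le a,b<q$, where $X,Z$
are the shift and clock matrices on $\mathbb{C}^q$. These operators form an
orthogonal basis. The support of a Weyl operator is the set of sites at which
it is not the identity. The model has the following ingredients.
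\begin{itemize}
\item The lattice is $\Lambda=(\mathbb{Z}/L\mathbb{Z})^\nu$ with $L$ even.
Each site carries a copy of $\mathbb{C}^q$.
\item Layer $t$ divides $\Lambda$ into pairs. If $t\equiv 2a-1$ or $2a$
modulo $2\nu$, where $1\le a\le\nu$, these are the pairs $\{x,x+e_a\}$ with
$x_a\equiv t$ modulo $2$.
\item Each pair in each layer receives an independent unitary \textit{gate}
with law $\mu$. We assume that $\mu$ is invariant, up to phases, under
$U\mapsto UV$ for every Weyl operator $V$ on the pair.
\item Each site in each layer is independently \textit{marked} with
probability $p$. After the gates of the layer have acted, the marked sites
are measured in the standard basis.
\end{itemize}
The gates and the marks together form the \textit{circuit}. We write $\rho_t$
for the state after layer $t$, conditioned on the circuit and on the outcomes
so far, and $\rho_t^A$ for its restriction to $A\subset\Lambda$. The
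expectation $\E_\varphi$ is over the circuit and over the outcomes, which
follow the Born rule for the initial state $\varphi$. Let $S$ be the von
Neumann entropy, let $\tau$ be the maximally mixed state, and let
$A_\ell=\{1,\ldots,\ell\}^\nu$. If $\varphi$ is pure then so is $\rho_t$, and
$S(\rho_t^A)$ is the entanglement between $A$ and its complement.

\begin{definition}[Residual entropy]
Let $F_L(t)=\E_\tau S(\rho_t)$. The \emph{residual entropy density} is
$$
	s(p)=\lim_{t\to\infty}\lim_{L\to\infty}L^{-\nu}F_L(t).
$$
\end{definition}

The limits exist by lemma \ref{lem:limit} below.

\begin{definition}[Observability]
The model is \emph{observable} if $p>0$ and the operators
$U^*|z\rangle\langle z|U$, with $U$ in the support of $\mu$ and $z$ in the
standard basis of $\mathbb{C}^q\otimes\mathbb{C}^q$, span all operators on a
pair.
\end{definition}

\begin{remark}
Recall that $\mu$ is a \emph{$2$-design} if
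$U^{\otimes 2}\otimes\bar U^{\otimes 2}$ has the same mean under $\mu$ as
under Haar measure. In that case
$$
	\E\sum_z|\langle z|UXU^*|z\rangle|^2=
	\frac{\Tr[X^*X]+|\Tr X|^2}{q^2+1}
$$
for every operator $X$, so the model is observable for every $p>0$. Both
theorems below therefore apply to Haar gates, and to uniform Clifford gates
when $q$ is prime.
\end{remark}

Our main result identifies the two phases.

\begin{theorem}
\label{thm:main}
If the model is observable, then
$$
	\lim_{\ell\to\infty}\ \limsup_{L,t\to\infty}\ \sup_\varphi\
	\big|\ell^{-\nu}\,\E_\varphi S(\rho_t^{A_\ell})-s(p)\big|=0.
$$
\end{theorem}

The supremum is over all initial states, and no relation between $L$ and $t$
is imposed. The theorem thus covers the steady state of a large finite
system, long after its mixed states have purified. Our second result shows
that both phases occur.

\begin{theorem}
\label{thm:phase}
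Let $\nu=1$ and let $\mu$ be a $2$-design. There are constants $p_0,c,C>0$
and an integer $L_0$, depending only on $q$, such that the following hold
whenever $p\le p_0$ and $L$ is a multiple of $L_0$.
\begin{enumerate}
\item[(a)] $F_L(t)\ge cL$ for all $t\le e^{cL}$.
\item[(b)] For every initial state $\varphi$, every interval $A$ and every
$t$,
$$
	\E_\varphi S(\rho_t^A)\ge c\min\{|A|,\,L-|A|,\,t\}-C.
$$
\end{enumerate}
In particular $s(p)\ge c$ for $p\le p_0$. On the other hand, $s(p)=0$ for
$p\ge 1/2$.
\end{theorem}

The last assertion is the percolation bound of Ref.\ \cite{SRN19}, which we
include for completeness.

We use the standard properties of entropy freely. In particular, removing a
site changes the entropy by at most $\log q$, and conditioning on a classical
variable with $r$ values lowers the mean entropy by an amount between $0$ and
$\log r$. We also need the Groenewold--Lindblad inequality \cite{Lin72}: if
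$\sum_zE_z^*E_z=\mathbf{1}$, then
\begin{equation}
\label{eq:gl}
	\sum_z p_z\,S(E_z\rho E_z^*/p_z)\le S(\rho),\qquad
	p_z=\Tr[E_z\rho E_z^*].
\end{equation}
Here $E_z$ may map into another space. To see this, purify $\rho$ and apply
concavity of the entropy on the purifying system.

\section{Observability and entanglement}
\label{sec:obs}

Theorem \ref{thm:main} is proved in two stages. We first show that knowledge
of the initial state eventually ceases to help in predicting the next
outcomes in a given region. This does not use observability. We then pass
from the predictions to the state of the region.

In this section the circuit starts in $\tau$, which we regard as half of a
maximally entangled state with a reference system $R$. Let $Y_t$ be the list
of all outcomes in layers $1,\ldots,t$, and let $A(t)$ denote the system
formed by the sites of $A$ after layer $t$. For a system $B$ and a classical
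variable $W$, let $H(B|W)$ be the entropy of the state of $B$ given $W$ and
the circuit, averaged over both. Conditional mutual informations, such as
$I(R:Z|W)=H(R|W)-H(R|W,Z)$, are understood in the same way. The conditional
state of $R$ and $\Lambda$ together is pure, so
\begin{equation}
\label{eq:ref}
	F_L(t)=H(\Lambda(t)|Y_t)=H(R|Y_t).
\end{equation}

\subsection{Merging of local predictions}

Let $A$ be a cube of even side $\ell$. The lattice contains
$N=\lfloor L/\ell\rfloor^\nu$ disjoint translates of $A$ by vectors with even
coordinates. Such translations preserve the law of the circuit, so
subadditivity gives
\begin{equation}
\label{eq:tile}
	F_L(t)\le N\,H(A(t)|Y_t)+(L^\nu-N\ell^\nu)\log q.
\end{equation}
Let $Y_t^A$ be the part of $Y_t$ obtained at sites of $A$, and put
$G(\ell,t)=H(A_\ell(t)|Y_t^{A_\ell})$. This number involves only the circuit
within distance $t$ of $A_\ell$, and is therefore the same for all
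$L\ge\ell+2t$.

\begin{lemma}
\label{lem:limit}
The limits $s_t=\lim_LL^{-\nu}F_L(t)=\lim_\ell\ell^{-\nu}G(\ell,t)$, along
even integers, exist and agree. Moreover, $s_t$ is nonincreasing in $t$.
\end{lemma}

\begin{proof}
By (\ref{eq:tile}) we have
$\limsup_LL^{-\nu}F_L(t)\le\inf_\ell\ell^{-\nu}G(\ell,t)$. Conversely, take
$L=\ell+2t$. Each site outside $A_\ell$ contributes one copy of
$\mathbb{C}^q$ and at most $t$ outcomes, so
$$
	F_L(t)\ge G(\ell,t)-(t+1)(L^\nu-\ell^\nu)\log q.
$$
These two bounds prove the first claim. The second follows from
(\ref{eq:ref}).
\end{proof}

To compare an arbitrary state with $\tau$, we randomize it. As in Ref.\
\cite{vH09}, this places the two observers in the same experiment.

\begin{lemma}
\label{lem:random}
For every state $\varphi$ there is a measurement of $R$, with outcome $V$,
such that
$$
	\E_\varphi S(\rho_t^A)=H(A(t)|V,Y_t)\qquad
	\forall\,t\ge 1,~A\subset\Lambda.
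$$
\end{lemma}

\begin{proof}
As $V$ ranges over the Weyl operators on $\Lambda$, the transposes of
$q^{-|\Lambda|}V\varphi V^*$ sum to the identity, and so define a measurement
of $R$. Given the outcome $V$, the initial state of $\Lambda$ is
$V\varphi V^*$. The operator $V$ can be absorbed in the gates of the first
layer without changing their law.
\end{proof}

Call a set \textit{aligned} if it is a union of pairs of layer $t+1$. For an
aligned set $O$, let $Z_O$ be the outcomes of layer $t+1$ in $O$. The parts of
this layer in disjoint aligned sets may be carried out in any order.

\begin{proposition}
\label{prop:merge}
Let $A$ be an aligned cube of even side $\ell$. There is an aligned set $O$,
disjoint from $A$, such that
$$
	I(R:Z_A|Y_t,Z_O)\le\delta_L(t):=\frac{F_L(t)-F_L(t+1)}{N}.
$$
\end{proposition}

\begin{proof}
Let $Z_1,\ldots,Z_N$ be the outcomes of layer $t+1$ in the $N$ translates of
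$A$. By the chain rule and (\ref{eq:ref}),
$$
	\sum_{j=1}^NI(R:Z_j|Y_t,Z_1,\ldots,Z_{j-1})
	\le H(R|Y_t)-H(R|Y_{t+1})=N\delta_L(t).
$$
Choose $j$ whose term is at most $\delta_L(t)$. Translate the $j$th cube back
to $A$, and let $O$ be the image of the first $j-1$ cubes.
\end{proof}

Note that $\delta_L(t)\to\ell^\nu(s_t-s_{t+1})$ as $L\to\infty$, and that
this limit vanishes as $t\to\infty$.

\subsection{From predictions to states}

Fix $A$ and $O$ as in proposition \ref{prop:merge} and $V$ as in lemma
\ref{lem:random}, and write $W=(Y_t,Z_O)$. Let $\varrho_W$ be the state of
$A(t)$ given the circuit and $W$, and let $\varrho_{V,W}$ be its state when
$V$ is given as well.

\begin{proposition}
\label{prop:obs}
If the model is observable, then
$$
	\E\|\varrho_{V,W}-\varrho_W\|_1\le C_\ell\,\delta_L(t)^{1/2},
$$
where $C_\ell$ does not depend on $L$, $t$ or $\varphi$.
\end{proposition}

\begin{proof}
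The gates and marks of layer $t+1$ in $A$ determine positive operators $M_z$
on $A$ such that $\Tr[\varrho M_z]$ is the probability of $Z_A=z$ in the
state $\varrho$. Consider the seminorm
$$
	\|X\|_{\mathrm{obs}}=\E\sum_z|\Tr[XM_z]|.
$$
With positive probability all of $A$ is marked. Hence
$\|X\|_{\mathrm{obs}}=0$ implies that $X$ annihilates every tensor product of
operators $U^*|z\rangle\langle z|U$, and so $X=0$ by observability. As the
dimension is finite, $\|X\|_1\le C'_\ell\|X\|_{\mathrm{obs}}$.

The random operator $\varrho_{V,W}-\varrho_W$ is independent of the gates and
marks that define $M_z$. With all probabilities conditioned on the circuit,
Pinsker's inequality gives
\begin{align*}
	\E\|\varrho_{V,W}-\varrho_W\|_{\mathrm{obs}}
	&=\E\sum_z|\Prob(Z_A=z|V,W)-\Prob(Z_A=z|W)|\\
	&\le\big(2\,I(V:Z_A|W)\big)^{1/2}.
\end{align*}
Since $V$ is obtained by measuring $R$, we have
$I(V:Z_A|W)\le I(R:Z_A|W)\le\delta_L(t)$.
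\end{proof}

The two states have been shown to merge only after the additional outcomes
$Z_O$ are revealed. This suffices, because revealing them can only lower the
entropy that we wish to bound from below.

\begin{proof} (Theorem \ref{thm:main}).
Let $\underline S_L(t)$ and $\overline S_L(t)$ be the infimum and supremum of
$\E_\varphi S(\rho_t^{A_\ell})$ over $\varphi$. We may assume that $\ell$ is
even, as changing it by one changes the entropy by $O(\ell^{\nu-1})$.
Conditioning on the first $2\nu$ layers shows that
\begin{equation}
\label{eq:restart}
	\underline S_L(t)\le\underline S_L(t+2\nu)\le
	\overline S_L(t+2\nu)\le\overline S_L(t).
\end{equation}
By lemma \ref{lem:random}, $\overline S_L(t)\le G(\ell,t)$ for
$L\ge\ell+2t$. Thus for every $T\ge 1$
$$
	\limsup_{L,t\to\infty}\overline S_L(t)\le
	\max_{T\le t<T+2\nu}G(\ell,t).
$$
Divide by $\ell^\nu$, and let $\ell\to\infty$ and then $T\to\infty$. By lemma
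\ref{lem:limit} this proves the upper bound.

For the lower bound, fix $t$ and let $A$ be an aligned cube that is either
$A_\ell$ or a translate of it by one site. By proposition \ref{prop:obs} and
uniform continuity of the entropy, there is a continuous function $\eta_\ell$
with $\eta_\ell(0)=0$ such that, for all $\varphi$,
$$
	\E_\varphi S(\rho_t^A)=H(A(t)|V,Y_t)\ge H(A(t)|V,W)
	\ge H(A(t)|W)-\eta_\ell(\delta_L(t)).
$$
Now carry out layer $t+1$ first in $A$, using (\ref{eq:gl}), and then in the
rest of the lattice:
$$
	H(A(t)|W)\ge H(A(t+1)|W,Z_A)\ge H(A(t+1)|Y_{t+1}).
$$
By (\ref{eq:tile}), the lower limit of the right hand side as $L\to\infty$ is
at least $\ell^\nu s_{t+1}\ge\ell^\nu s(p)$. Returning from $A$ to $A_\ell$,
we obtain
$$
	\liminf_{L\to\infty}\underline S_L(t)\ge\ell^\nu s(p)
	-\eta_\ell(\ell^\nu(s_t-s_{t+1}))-2\ell^{\nu-1}\log q.
$$
Apply this for $T\le t<T+2\nu$, extend it to all later times by
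(\ref{eq:restart}), and let $T\to\infty$. The result is
$$
	\liminf_{L,t\to\infty}\underline S_L(t)\ge
	\ell^\nu s(p)-2\ell^{\nu-1}\log q,
$$
which completes the proof.
\end{proof}

\section{Operator spreading and decoupling}
\label{sec:block}

From now on $\nu=1$ and $\mu$ is a $2$-design. Let $m$ be a large even
integer, and put
$$
	n=m^2,\qquad\lambda=\frac{2q}{q^2+1}\in[1/q,\,4/5].
$$
Constants denoted by $C$ depend only on $q$ and may change from line to line.

A \textit{block} is the following diamond shaped piece of brickwork on the
sites $1,\ldots,2n$. Put $d(j)=\min\{j,2n+1-j\}$. There are $2n-1$ layers,
and layer $r$ tiles the interval $\{j:d(j)>|n-r|\}$ by gates. In this section
a block contains no measurements, so it is a random unitary $U$. Expand
$$
	UPU^*=\sum_{P'}c(P,P')\,P',\qquad K(P,P')=\E|c(P,P')|^2,
$$
where $P,P'$ are Weyl operators. Schur orthogonality, applied to each gate,
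yields two well known facts \cite{HL09,NVH18}. First, the coefficients
$c(P,P')$ of distinct pairs are orthogonal in $L^2$. Second, $K$ is the
transition matrix of the following chain: each gate leaves the identity on
its pair unchanged, and replaces any other Weyl operator on its pair by a
uniformly random one different from the identity. As the block is symmetric
in time, $K$ is a symmetric matrix.

We call each half of the $2n$ sites a \textit{segment}, and divide each
segment into $m$ consecutive \textit{cells} of length $m$. For a Weyl
operator $P$, let $B(P)$ be the union over all cells of the smallest interval
that contains the part of $\supp P$ in that cell. There are at most
$(m^2+1)^{2m}$ possible sets $B(P)$.

\begin{definition}[Split pairs]
A Weyl operator $P$ on one segment is \emph{heavy} if $|B(P)|\ge n/10$, and
\emph{light} otherwise. A pair $(P,P')$ on a block is \emph{split} if its
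four restrictions to segments include both a heavy and a light operator.
\end{definition}

We will show that split pairs have an exponentially small effect on any
experiment. Let $u_B$ be the uniform distribution on the Weyl operators
supported in $B$, regarded as a vector. The first step is to show that the
chain remembers little about $P$ beyond $B(P)$.

\begin{lemma}
\label{lem:forget}
For large $n$ and all $P,P'$,
$$
	K(P,P')\le e^{Cn^{3/4}}(Ku_{B(P)})(P')+q^{-10n}.
$$
\end{lemma}

\begin{proof}
Attach to each gate $g$ an independent uniform Weyl operator
$\zeta_g\ne\mathbf{1}$, which is to be its output whenever its input is not
the identity. This defines an output $\Xi(P)$ with law $K(P,\cdot)$ for all
inputs $P$ at once. Call an output wire of $g$ \textit{open} if $\zeta_g$ is
not the identity on it; every gate has at least one. The support of $\Xi(P)$
is the set of final wires reached from $\supp P$ by open paths directed
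forward in time, and on this set $\Xi(P)$ is determined by $\zeta$.

Suppose that $B(P)$ meets a cell in $[a,b]$ with $a<b$. Follow from $a$ the
open path that takes the right wire whenever it can, and from $b$ the one
that takes the left wire whenever it can. Call the cell \textit{sealed} if
these two paths enter a common gate. Paths cannot change their order without
sharing a gate. Hence, for a sealed cell, every open path from $[a,b]$ to a
final wire meets one of these two, and $[a,b]$ reaches the same final wires
as $\{a,b\}$. Cells with at most one point of $\supp P$ are also called
sealed.

Let $D=\lceil n^{3/4}\rceil$, and call a cell \textit{inner} if $d>D$ on it.
For an inner cell, let $r\le n-D$ be the first layer that covers both $a$ and
$b$. The two paths enter gates at distance at most $2m$ in layer $r$, and
each passes through a gate in every layer from $r$ to $n$. Until they meet,
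each independently takes a unit step towards the other with probability
$q^2/(q^2+1)$, and a unit step away otherwise. Each such step multiplies the
mean of $q^{\text{distance}}$ by $\lambda$. The cell is therefore unsealed
with probability at most $q^{2m}\lambda^{2D}\le\lambda^D$.

An open path that starts to the left of $a$ stays weakly to the left of the
path from $a$, and likewise on the right of $b$. Thus two open paths that
start on opposite sides of an unsealed cell never share a gate. If $2w$ given
inner cells are unsealed, the paths belonging to every second one of them use
disjoint sets of gates. The probability of any such family of trajectories
factorizes, so this event has probability at most $\lambda^{Dw}$. There are
at most $2^{2m}$ choices of cells. Taking $w=\lceil Cn^{1/4}\rceil$, we find
that the event $\Omega$ that fewer than $2w$ inner cells are unsealed has
probability at least $1-q^{-10n}$.

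Let $\tilde P$ have law $u_{B(P)}$ and be independent of $\zeta$. Suppose that
$\tilde P$ is not the identity at the endpoints $a,b$ of each nonempty sealed
inner cell, and that it agrees with $P$ on all the other cells. Then
$\Xi(\tilde P)=\Xi(P)$. Given $\zeta\in\Omega$, this has probability at least
$$
	(3/4)^{4m}\,q^{-2(2wm+2D+2m)}\ge e^{-Cn^{3/4}}.
$$
Therefore
$\Prob(\Xi(P)=P',\,\Omega)\le e^{Cn^{3/4}}\Prob(\Xi(\tilde P)=P')$, as
required.
\end{proof}

The vectors $v_B=q^{|B|}u_B$ satisfy
$\langle v_B,v_{B'}\rangle=q^{-|B\triangle B'|}$. Their evolution is the
domain wall walk of Ref.\ \cite{NVH18}, from which we obtain the following
bound.

\begin{lemma}
\label{lem:wall}
We have $\langle v_{B'},Kv_B\rangle\le 1$ for all $B,B'$. If $n$ is large and
$B=B(P)$, $B'=B(P')$ for a split pair, then
$\langle v_{B'},Kv_B\rangle\le\lambda^{n/100}$.
\end{lemma}

\begin{proof}
A gate $g$ fixes $v_B$ unless exactly one of its two sites lies in $B$. In
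that case a direct computation shows that it maps $v_B$ to
$\frac{\lambda}{2}(v_{B\cup g}+v_{B\setminus g})$. Let $B$ evolve by making
each of these two moves with probability $1/2$. If $M$ is the number of moves
and $B_*$ is the final set, then
$$
	\langle v_{B'},Kv_B\rangle=\E\big(\lambda^Mq^{-|B_*\triangle B'|}\big)
	\le\E\big(\lambda^{M+|B_*\triangle B'|}\big).
$$
It remains to show that the exponent is at least $n/100$ for a split pair.

Suppose that it is smaller. Then fewer than $n/100$ sites ever change their
membership along the sequence $B,\ldots,B_*,B'$. Since there is a heavy and a
light restriction, at least $9n/100$ sites belong to all these sets, and at
least as many belong to none. At most $n/20$ sites have $d\le n/40$, so we can
choose one site of each kind with $d>n/40$. At all times some bond between
these two sites has exactly one end in the current set. Any two consecutive
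layers with $|n-r|\le n/40$ place a gate on every bond between the two sites,
and so they contain a move. Thus $M\ge\lfloor n/40\rfloor$, a contradiction.
\end{proof}

For a set $\mathcal{F}$ of pairs of Weyl operators, define
$$
	\alpha(\mathcal{F})=\sum_{B,B'}q^{|B|+|B'|}
	\max\{K(P,P'):(P,P')\in\mathcal{F},~B(P)=B,~B(P')=B'\},
$$
where the maximum of the empty set is zero.

\begin{corollary}
\label{cor:alpha}
For large $n$ we have $\alpha(\mathcal{F})\le e^{Cn^{3/4}}$ for every
$\mathcal{F}$, and $\alpha(\mathcal{F})\le e^{Cn^{3/4}}\lambda^{n/100}$ if
$\mathcal{F}$ is the set of split pairs.
\end{corollary}

\begin{proof}
As $K$ is symmetric, lemma \ref{lem:forget} applies to each argument in turn.
With $B=B(P)$ and $B'=B(P')$, so that $|B|+|B'|\le 4n$, this gives
$$
	q^{|B|+|B'|}K(P,P')\le
	e^{Cn^{3/4}}\big(\langle v_{B'},Kv_B\rangle+q^{-6n}\big).
$$
Apply lemma \ref{lem:wall} and sum over at most $(m^2+1)^{4m}$ pairs
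$(B,B')$.
\end{proof}

We now explain the role of $\alpha$. Let $\Pi_P$ be the orthogonal projection
onto $P$ in the space of operators. The \textit{truncation} of a linear map
$\mathcal{N}$ on this space is
$$
	\mathcal{N}^{\mathcal{F}}=\sum_{(P,P')\in\mathcal{F}}
	\Pi_{P'}\,\mathcal{N}\,\Pi_P.
$$
Consider an experiment in which a fixed initial state is subjected to a
finite sequence of operations. Some of these are independent blocks
$b\in\Gamma$, and the others are fixed quantum instruments. The probability
$g(y)$ of a sequence of outcomes $y$ is a multilinear function of the maps
$X\mapsto U_bXU_b^*$. Let $g_{\mathcal{F}}(y)$ be its value when each of these
maps is truncated to a set $\mathcal{F}_b$.

\begin{proposition}
\label{prop:decouple}
For every such experiment,
$\E\sum_y|g_{\mathcal{F}}(y)|\le\prod_{b\in\Gamma}\alpha(\mathcal{F}_b)^{1/2}$.
\end{proposition}

\begin{proof}
Let $\mathrm{Ch}(\mathcal{N})=q^{-2n}\sum_P\bar P\otimes\mathcal{N}(P)$ be the
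Choi matrix of $\mathcal{N}$. The multilinear function in question has the
form $\Tr[\Theta_y\bigotimes_b\mathrm{Ch}(\mathcal{N}_b)]$, and
$\Theta_y\ge 0$. Indeed, write the initial state and the instruments in Kraus
form. On the maps $\mathcal{N}_b(X)=E_bXE_b'^*$ the function then equals
$\sum_i\phi_i(\bigotimes_bE_b)\overline{\phi_i(\bigotimes_bE_b')}$ for certain
linear functionals $\phi_i$, which is a positive semidefinite form.

Write $\Theta_y=q^{2n|\Gamma|}\pi_y\,\omega_y$ with $\pi_y\ge 0$ and
$\omega_y$ a density matrix. The completely depolarizing channel has Choi
matrix $q^{-2n}\mathbf{1}$. So $\pi_y$ is the probability of $y$ when every
block is replaced by this channel, and $\sum_y\pi_y=1$. Moreover,
$$
	g_{\mathcal{F}}(y)=\pi_y\sum_{(P_b,P_b')\in\mathcal{F}_b}
	\Big(\prod_bc_b(P_b,P_b')\Big)
	\Tr\Big[\omega_y\bigotimes_b\bar P_b\otimes P_b'\Big].
$$
By independence and orthogonality,
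$$
	\E|g_{\mathcal{F}}(y)|^2=\pi_y^2\sum_{(P_b,P_b')\in\mathcal{F}_b}
	\Big(\prod_bK(P_b,P_b')\Big)
	\Big|\Tr\Big[\omega_y\bigotimes_b\bar P_b\otimes P_b'\Big]\Big|^2.
$$
Group the terms according to the sets $B(P_b)$ and $B(P_b')$. For any density
matrix $\omega$ and any set of sites $B$ we have
$$
	\sum_{\supp P\subset B}|\Tr[\omega P]|^2
	=q^{|B|}\,\Tr[(\omega^B)^2]\le q^{|B|}.
$$
Hence $\E|g_{\mathcal{F}}(y)|^2\le\pi_y^2\prod_b\alpha(\mathcal{F}_b)$. Take
square roots and sum over $y$.
\end{proof}

\section{The one dimensional case}
\label{sec:one}

We prove parts (a) and (b) of theorem \ref{thm:phase} together. Put $L_0=4n$,
where $n$ will be chosen below, and let $k=L/n$.

\subsection{Coarse graining}

Denote by $(j,r)$ the gate on $\{j,j+1\}$ in layer $r$. For
$i\equiv\theta$ modulo $2$, the gates
$$
	(in+a-b,\ \theta n+a+b),\qquad 0\le a,b<n,
$$
form a block, which we assign to row $\theta$. These blocks partition the
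gates, and themselves form a brickwork circuit on $k$ segments. We assign each
mark to the gate that precedes it. Blocks then contain marks independently,
each with probability at most $2n^2p$.

We complete the rows $\theta\le\lfloor t/n\rfloor$ by adding independent
unmarked gates after layer $t$. This does not change $S(\rho_t)$, and changes
the entropy of an interval by at most $Cn$. In case (a) we also add unmarked
gates before layer $1$, so that the circuit begins with the complete row
$-1$; these gates leave $\tau$ unchanged. In case (b) we condition on the
circuit and the outcomes in the rows $\theta\le 0$, which only changes the
initial state. We are left with $T$ complete rows, which we renumber
$1,\ldots,T$. Here $T=\lfloor t/n\rfloor+2$ in case (a) and
$T=\lfloor t/n\rfloor$ in case (b).

Next we select $h$ segments. In case (a) we select all of them, so $h=k$, and
we assume that $t\le 2^k$. In case (b) we first shrink $A$ to a union of $k'$
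segments, at a cost of $Cn$ in entropy. We put
$$
	h=\min\{k',\,k-k',\,T\}\ge n^{-1}\min\{|A|,\,L-|A|,\,t\}-2
$$
and select the last $h$ segments of $A$. We may assume that $h\ge 2$, as (b)
is trivial otherwise.

From each selected segment we extract one qubit. For large $n$ there is a
qubit code of length $n$ and distance at least $n/10$ \cite{CS96}. Embedding
$\mathbb{C}^2$ in $\mathbb{C}^q$, we obtain an isometry
$\iota:\mathbb{C}^2\to(\mathbb{C}^q)^{\otimes n}$ such that $\iota^*P\iota$ is
a multiple of the identity for every light $P$. At the end of the circuit,
apply to each selected segment the instrument with Kraus operators
$(2q^n)^{-1/2}\iota^*V^*$, whose outcome $V$ ranges over the Weyl operators.
In case (b), measure the rest of $A$ in the standard basis and discard its
complement. Let $\xi$ be the conditional state of the $h$ qubits. By
(\ref{eq:gl}), it suffices to bound $\E S(\xi)$ from below. We have
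\begin{equation}
\label{eq:minent}
	\E S(\xi)\ge-\log\E\|\xi\|,\qquad
	\|\xi\|\le 2^{-h}\sum_Q|\Tr[\xi Q]|,
\end{equation}
where $Q$ ranges over the $4^h$ tensor products of Pauli matrices. Fix
$Q\ne\mathbf{1}$. For a sequence $y$ of all the outcomes, let $f(y)$ be
$\Tr[\xi Q]$ multiplied by the probability of $y$ given the circuit. Then
$\E|\Tr[\xi Q]|=\E\sum_y|f(y)|$, where the second expectation is over the
circuit alone.

Consider the square grid $(\mathbb{Z}/k\mathbb{Z})\times\{0,\ldots,T\}$, whose
vertex $(i,\theta)$ stands for segment $i$ after $\theta$ rows. The blocks
are the black squares of a checkerboard coloring of this grid. At each vertex
insert the sum of the two projections onto the spans of the heavy and of the
light operators. This gives $f=\sum_\sigma f_\sigma$, where $\sigma$ labels
each vertex as heavy or light. A block is \textit{split} in $\sigma$ if both
labels occur among its four corners.

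Let $\Sigma$ be the set of vertices at height $T$ whose qubits lie in the
support of $Q$. Let $J$ be the set of all vertices at height $0$ in case (a),
and the set of the $h$ vertices at height $T$ that follow $A$ in case (b).
Then $f_\sigma=0$ unless $\sigma$ is heavy on $\Sigma$ and light on $J$. The
first condition holds by the choice of $\iota$, because Pauli matrices other
than the identity are traceless. The second holds because both $\tau$ and the
trace involve only the identity operator. We call such $\sigma$
\textit{admissible}.

\begin{lemma}
\label{lem:local}
Given $\varepsilon>0$, we can choose $n$ and then $p_0>0$ so that the
following holds for $p\le p_0$. Let $\Gamma,\Gamma'$ be disjoint sets of
blocks with $|\Gamma'|\le 8|\Gamma|$. Let $f_{\Gamma,\Gamma'}$ be the sum of
$f_\sigma$ over all $\sigma$ in which every block of $\Gamma$, and no block of
$\Gamma'$, is split. Then
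$\E\sum_y|f_{\Gamma,\Gamma'}(y)|\le\varepsilon^{|\Gamma|}$.
\end{lemma}

\begin{proof}
The function $f_{\Gamma,\Gamma'}$ is obtained from $f$ by truncating the maps
of the blocks in $\Gamma$ to the split pairs, and those in $\Gamma'$ to the
remaining pairs. Denote these sets by $\mathcal{F}_b$, and condition on the
marks.

Each $\Pi_P$ is an average of conjugations by Weyl operators, with
coefficients of modulus one. The truncation of a block that contains marks is
therefore a linear combination of instruments, whose coefficients have total
modulus at most $q^{8n}$. Expand all such blocks of $\Gamma\cup\Gamma'$ in
this way, and condition on all gates outside the unmarked blocks of
$\Gamma\cup\Gamma'$. If we add a final measurement of $Q$, each term takes the
form $g_{\mathcal{F}}(y,+1)-g_{\mathcal{F}}(y,-1)$, and proposition
\ref{prop:decouple} applies. Averaging over the marks, we obtain
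$$
	\E\sum_y|f_{\Gamma,\Gamma'}(y)|\le\prod_{b\in\Gamma\cup\Gamma'}
	\big(\alpha(\mathcal{F}_b)^{1/2}+2n^2p\,q^{8n}\big).
$$
Define $p_0$ by $2n^2p_0q^{8n}=\lambda^n$. By corollary \ref{cor:alpha} the
product is at most $(e^{Cn^{3/4}}\lambda^{n/200})^{|\Gamma|}$, and it remains
to take $n$ large.
\end{proof}

\subsection{Contours}

Call two blocks neighbors if their centers are within Euclidean distance $2$,
so that each block has at most eight. A \textit{cluster} of $\sigma$ is a
connected component of its split blocks. A connected set of blocks $\gamma$ is
\textit{close} to a vertex $x$ if it lies within distance $20|\gamma|$ of $x$
in the supremum norm. In case (a) only, we call $\gamma$ \textit{long} if
$|\gamma|\ge k/6$.

\begin{lemma}
\label{lem:contour}
If $\sigma$ is admissible and $x\in\Sigma$, then some cluster of $\sigma$ is
close to $x$ or is long.
\end{lemma}

\begin{proof}
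In case (a) we work in the whole grid. In case (b) we work in the rectangle of
height $h$ whose top side consists of the $h$ selected vertices followed by
$J$. The bonds whose ends have different labels separate $x$ from the
connected set $J$. By planar duality, a minimal separating set of such bonds
is crossed by a simple dual path, which is either closed or joins two points
of the boundary. Let $l$ be its number of bonds.

Every bond is a side of a block, except possibly the horizontal bonds at
heights $0$ and $T$. The path crosses such bonds only at its ends. It crosses
at least one other bond, because $x$ can be joined to $J$ without using them.
Consecutive bonds of the path border a common square, so their blocks are
equal or are neighbors. These blocks are split, and hence belong to a single
cluster $\gamma$, with $l\le 4|\gamma|+2\le 6|\gamma|$. The diameter of
$\gamma$ is at most $2|\gamma|$, so $\gamma$ is close to $x$ as soon as one
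end of the path lies within distance $l$ of $x$.

In case (a), a closed path winds around the cylinder. Then $l\ge k$ and
$\gamma$ is long. Any other path has both ends at the top, and cuts off an
interval of length at most $l$ that contains $x$.

In case (b), one end lies on the top side between $x$ and $J$, at a distance
$r\le h-1/2$ from $x$. The other end lies on the top side beyond $x$, or on
one of the three other sides. In each case $l\ge r$.
\end{proof}

\begin{proposition}
\label{prop:pauli}
There are $n$ and $p_0>0$, depending only on $q$, such that
$\E|\Tr[\xi Q]|\le 10^{-|\Sigma|}$ for all $Q$ and all $p\le p_0$.
\end{proposition}

\begin{proof}
Let $\mathcal{R}$ be the family of connected sets of blocks that are long or
are close to a point of $\Sigma$, and let $\mathcal{R}(\sigma)$ consist of
those that are clusters of $\sigma$. For $\mathcal{G}\subset\mathcal{R}$ put
$\|\mathcal{G}\|=\sum_{\gamma\in\mathcal{G}}|\gamma|$, and let
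$\chi(\mathcal{G})$ be the indicator of $\|\mathcal{G}\|\ge|\Sigma|/41$. A set
$\gamma$ is close to at most $41|\gamma|$ points of $\Sigma$, and
$|\Sigma|\le k$. By lemma \ref{lem:contour}, therefore,
$\chi(\mathcal{R}(\sigma))=1$ for every admissible $\sigma$.

By M\"obius inversion we can write
$\chi(\mathcal{G}')=\sum_{\mathcal{G}\subset\mathcal{G}'}\hat\chi(\mathcal{G})$.
As $\chi$ is increasing,
$|\hat\chi(\mathcal{G})|\le 2^{|\mathcal{G}|}\chi(\mathcal{G})$. Thus
$$
	f=\sum_\sigma\chi(\mathcal{R}(\sigma))f_\sigma
	=\sum_{\mathcal{G}\subset\mathcal{R}}\hat\chi(\mathcal{G})
	\sum_{\sigma:\,\mathcal{R}(\sigma)\supset\mathcal{G}}f_\sigma.
$$
If the inner sum is not empty, the members of $\mathcal{G}$ are disjoint and
no two of them contain neighboring blocks. The inner sum then equals
$f_{\Gamma,\Gamma'}$, where $\Gamma$ is their union and $\Gamma'$ consists of
the neighbors of $\Gamma$ outside it. Lemma \ref{lem:local} gives
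$$
	\E\sum_y|f(y)|\le\sum_{\mathcal{G}\subset\mathcal{R}}
	2^{|\mathcal{G}|}\chi(\mathcal{G})\,\varepsilon^{\|\mathcal{G}\|}
	\le\varepsilon^{|\Sigma|/82}
	\exp\Big(2\sum_{\gamma\in\mathcal{R}}\varepsilon^{|\gamma|/2}\Big).
$$
A given block lies in at most $(8e)^r$ connected sets of size $r$. Long sets
occur only in case (a), where there are at most $k2^{k+1}$ blocks. Hence
$$
	\sum_{\gamma\in\mathcal{R}}\varepsilon^{|\gamma|/2}\le
	|\Sigma|\sum_{r\ge 1}(41r)^2(8e\sqrt\varepsilon)^r
	+k2^{k+1}\sum_{r\ge k/6}(8e\sqrt\varepsilon)^r\le\frac{|\Sigma|}{2}
$$
if $\varepsilon$ is below an absolute constant. We conclude that
$\E|\Tr[\xi Q]|\le(e\,\varepsilon^{1/82})^{|\Sigma|}$, and the claim follows
by decreasing $\varepsilon$ once more.
\end{proof}

\begin{proof} (Theorem \ref{thm:phase}).
By proposition \ref{prop:pauli} and (\ref{eq:minent}),
$$
	\E S(\xi)\ge-\log\big(2^{-h}(1+3/10)^h\big)\ge 2h/5.
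$$
This proves (a) and (b) with $c=2/(5n)$; note that $e^{cL}\le 2^k$.

Now let $p\ge 1/2$. Regard the gates as vertices, and the unmarked wires
between them as open bonds. This is bond percolation on a square lattice with
parameter $1-p$. Given the outcomes, a marked wire carries a projection of
rank one. So $\rho_t$, for the initial state $\tau$, is a tensor product over
the open clusters, and the factor of a cluster that does not meet the first
layer is pure. Hence $s_t$ is at most $\log q$ times the probability that the
origin is connected to distance $t-1$. This probability tends to zero by the
theorem of Harris \cite{Har60}.
\end{proof}

\subsection{Some remarks}

In simulations one often measures the entanglement of half of the chain.
Theorem \ref{thm:phase} determines its order for small $p$. At other rates,
theorem \ref{thm:main} still shows that a positive residual entropy excludes
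an area law, and that a vanishing one excludes a volume law.

\begin{corollary}
Consider an observable model with $\nu=1$. Let $L$ be a multiple of four, and
let the initial state $\varphi$ be invariant under translation by two sites.
As $L,t\to\infty$, the entropy $\E_\varphi S(\rho_t^{A_{L/2}})$ tends to
infinity if $s(p)>0$, and is $o(L)$ if $s(p)=0$.
\end{corollary}

\begin{proof}
Let $\ell\le L/2$ be even. Apply the weak monotonicity inequality
$S(\rho^B)+S(\rho^{B'})\ge S(\rho^{B\setminus B'})+S(\rho^{B'\setminus B})$ to
$A_{L/2}$ and its translate by $\ell$. Together with subadditivity, this gives
$$
	\E_\varphi S(\rho_t^{A_\ell})\le\E_\varphi S(\rho_t^{A_{L/2}})
	\le\frac{L}{2\ell}\,\E_\varphi S(\rho_t^{A_\ell})+\ell\log q.
$$
Both claims now follow from theorem \ref{thm:main}.
\end{proof}

Finally, theorem \ref{thm:main} can fail without observability.

\begin{example}
Let each gate be a tensor product of two independent Haar unitaries on single
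sites, so that a pure product state never becomes entangled. For $p>0$ the
model is observable, and indeed $s(p)=0$, because every site is eventually
measured. For $p=0$ it is not observable, and $s(0)=\log q$ although the
entanglement of a product state remains zero. Thus residual entropy forces
entanglement because it has survived measurements that are able to detect any
local information.
\end{example}

\end{document}
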